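# The Merino–Welsh conjecture holds for simple graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Merino and Welsh conjectured that a loopless, bridgeless graph has at least as many acyclic orientations, or at least as many totally cyclic orientations, as it has spanning trees. We prove this, in the stronger additive form, for all simple graphs and all 3-edge-connected multigraphs. We prove the multiplicative form for all simple 3-edge-connected graphs, and hence for all simple 3-connected graphs. In contrast, the conjecture fails for matroids of any prescribed girth and cogirth $g\ge3$. This disproves a conjecture of Knauer, Martínez-Sandoval and Merino.

## 1. Introduction

For a graph or matroid with Tutte polynomial $T$, put
$$\tau=T(1,1),\qquad \alpha=T(2,0),\qquad \alpha^*=T(0,2).$$
For a connected graph these count spanning trees, acyclic orientations and totally cyclic orientations.

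Let $G$ be a connected graph with $n$ vertices and $m\ge1$ edges, without loops or bridges. Merino and Welsh [15] conjectured in 1999 that $\max\{\alpha,\alpha^*\}\ge\tau$. Conde and Merino [6] proposed the successively stronger *additive* and *multiplicative* forms $\alpha+\alpha^*\ge2\tau$ and $\alpha\alpha^*\ge\tau^2$.

### Previous results

The best density conditions are due to Váli [20], improving work that began with Thomassen [19]. The conjecture holds if $m\le1.64(n-1)$ or $m\ge2.55(n-1)$. The multiplicative form holds if $m\le1.21(n-1)$ or $m\ge5.62(n-1)$.

The conjecture is also known for threshold graphs [6], and for subcubic graphs and planar triangulations [19]. The multiplicative form is known for series-parallel graphs [16], graphs of pathwidth at most three [17] and chordal graphs [22]; see [4] for joins. These results leave open, for example, simple 4-regular graphs and 3-connected planar graphs.

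For matroids the conjecture is false [2]. The least $x$ for which $T(x,0)T(0,x)\ge T(1,1)^2$ holds for all matroids without loops and coloops is $2.22668\ldots$, by Liu [13] and Chen and Xie [5], following [11, 3, 7]. Knauer, Martínez-Sandoval and Merino [12] bounded $\tau^2/(\alpha\alpha^*)$ under restrictions on the lattice of cyclic flats.

### New results

**Theorem 1.** *Let $G$ be a connected graph without loops or bridges.*

1. *If $G$ is simple, then $\alpha(G)+\alpha^*(G)\ge2\tau(G)$.*
2. *If $G$ is 3-edge-connected, with parallel edges allowed, then $\alpha(G)+\alpha^*(G)\ge2\tau(G)$.*
3. *If $G$ is simple and 3-edge-connected, then $\alpha(G)\alpha^*(G)\ge\tau(G)^2$.*

All three parts follow from one inequality. For a matroid $M$ without loops or coloops, let $\mathrm{pe}(M)$ be the number of elements minus the number of parallel classes, and let $\mathrm{se}(M)=\mathrm{pe}(M^*)$. Throughout the paper,
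$$\theta=\frac8{15},\qquad\varphi=\frac7{15},\qquad (K,L)=\begin{cases}(1.042,\ 1)&\text{in the graphic case,}\\(1.045,\ 0.998)&\text{in the cographic case.}\end{cases}$$

**Theorem 2.** *Every nonempty graphic, respectively cographic, matroid $M$ without loops or coloops satisfies*
$$\Psi(M):=\frac{\tau(M)}{K^{\mathrm{pe}(M)}L^{\mathrm{se}(M)}\,\alpha(M)^{\theta}\,\alpha^*(M)^{\varphi}}\le0.995 .$$

*Proof of Theorem 1 from Theorem 2.* If $G$ is simple, apply Theorem 2 to $M(G)$ to get $\tau\le0.995\,\alpha^\theta(\alpha^*)^\varphi$. If $G$ is 3-edge-connected, apply it to $M^*(G)$ to get $\tau\le0.995\,\alpha^\varphi(\alpha^*)^\theta$. Parts 1 and 2 follow because
$$x^\theta y^\varphi\le\theta^\theta\varphi^\varphi(x+y)\le0.502(x+y).$$
Multiplying the two bounds gives part 3. ∎

We do not settle the conjecture for multigraphs that have both parallel edges and a 2-edge-cut. For these, Theorem 2 gives $\tau\le1.045^{\min\{\mathrm{pe},\mathrm{se}\}}\max\{\alpha,\alpha^*\}$.

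The counterexamples of [2] are built from parallel pairs, so one might expect Theorem 1 to extend to matroids. Indeed, weakening a conjecture of Csikvári [7], it was conjectured in [12, Conjecture 2] that $\tau^2/(\alpha\alpha^*)$ is bounded for matroids of girth and cogirth $g\ge3$. This fails for every $g$.

**Theorem 3.** *For every $g\ge3$, the ratio $\tau/\max\{\alpha,\alpha^*\}$ is unbounded on matroids whose girth and cogirth both equal $g$.*

### Method and conventions

We combine two upper bounds on $\tau$. The first holds for general matroids and involves $\alpha$ and $\alpha^*$ (Section 2). The second is specific to graphs and their duals (Section 3). Their weighted geometric mean proves Theorem 2 when every element is in a series or parallel pair (Section 4). An induction by deletion, contraction and subdivision handles the rest (Section 5).

Reducing to series and parallel classes goes back to Jackson [11], and the core in Section 4 is that of [12]. Replacing one subnetwork by another is an idea of Noble and Royle [16].

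Matroid terminology follows [18]. We write $\nu(X)=|X|-r(X)$, so that $\alpha(M)=\sum_X(-1)^{\nu(X)}$. We use Harris's inequality [10]: under a product measure, an increasing function and a decreasing function have nonpositive covariance. Logarithms are natural, and $\mathrm e$ is Euler's number. The only numerical inputs are the displayed values of elementary functions.

## 2. Acyclic orientations and random independent sets

Let $N$ be a matroid on $E$ and let $p\in[0,1]^E$. Let $Y_p$ contain each $e$ independently with probability $p_e$. Define
$$A(N;p)=\mathbb E\,(-1)^{\nu(Y_p)},\qquad I(N;p)=\mathbb P(Y_p\text{ is independent}).$$

The next lemma is an equality for a triangle. Its proof borrows from [3] the idea of applying Harris's inequality to activities in a random order.

**Lemma 4.** *If $N$ is simple and $\sigma\in[0,\frac12]^E$, then $A(N;\sigma)\ge I(N;2^{1/3}\sigma)$.*

*Proof.* Consider the polynomial $Z(p,z)=\mathbb E(1-z)^{\nu(Y_p)}$. It equals $I(N;p)$ at $z=1$ and $A(N;p)$ at $z=2$.

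Fix a linear order on $E$. For an independent set $F$, call $f\notin F$ *active* if $F\cup\{f\}$ contains a circuit with least element $f$. Scanning a set $X$ in decreasing order, the greedy algorithm returns $F$ exactly when $X$ consists of $F$ and some active elements. Hence
$$Z(p,z)=\sum_Fp^F\prod_{g\notin F}\omega_g,\qquad \omega_g=\begin{cases}1-zp_g&\text{if $g$ is active,}\\1-p_g&\text{otherwise,}\end{cases}$$
where $F$ runs over independent sets and $p^F=\prod_{e\in F}p_e$. Therefore
$$-\frac{\partial Z}{\partial z}=\sum_fp_f\sum_{F:\,f\in\mathrm{cl}(F)\setminus F}p^F\,\mathbf 1[f\text{ active}]\prod_{g\notin F\cup\{f\}}\omega_g.\tag{1}$$

Adding $f$ to a set multiplies $(1-z)^\nu$ by $1-z$ if the set spans $f$, and by $1$ otherwise. The same greedy expansion in $N\setminus f$ thus gives
$$-\frac{\partial Z}{\partial p_f}=z\sum_{F:\,f\in\mathrm{cl}(F)\setminus F}p^F\prod_{g\notin F\cup\{f\}}\omega_g.\tag{2}$$

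Suppose that $z\ge1$ and $zp_g\le1$ for all $g$. Order $E$ by independent uniform labels in $[0,1]$. Fix $F$ and $f$, and condition on the labels in $F$. The events "$g$ is active", for $g\notin F$, are then independent, and their probabilities increase with those labels. So the conditional mean of $\prod_{g\notin F\cup\{f\}}\omega_g$ is nonnegative and decreasing in those labels.

Every circuit has at least three elements, so $\mathbb P(f\text{ active})\le\frac13$. By Harris's inequality,
$$\mathbb E\Big[\mathbf 1[f\text{ active}]\prod_{g\notin F\cup\{f\}}\omega_g\Big]\le\frac13\,\mathbb E\prod_{g\notin F\cup\{f\}}\omega_g .$$
Averaging (1) and (2) over the order gives
$$\frac{\partial Z}{\partial z}-\frac1{3z}\sum_fp_f\frac{\partial Z}{\partial p_f}\ge0.$$

Now take $p(z)=(2/z)^{1/3}\sigma$ for $1\le z\le2$. Then $zp_g(z)\le1$, and the last inequality says that $Z(p(z),z)$ is nondecreasing. Compare $z=1$ with $z=2$. ∎

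We also need a standard fact; compare [9, Theorem 2.38].

**Lemma 5.** *Let $\mathcal D\subseteq2^E$ be closed under taking subsets, and let $0<\gamma\le1$. If $1-p'_e\ge(1-p_e)^\gamma$ for all $e$, then $\mathbb P(Y_{p'}\in\mathcal D)\ge\mathbb P(Y_p\in\mathcal D)^\gamma$.*

*Proof.* Induct on $|E|$. Fix $e$ and put $q=1-p_e$. Let $x\ge y$ be the probabilities that $Y_p\in\mathcal D$ when $e$ is forced to be absent, respectively present. By induction,
$$\mathbb P(Y_{p'}\in\mathcal D)\ge q^\gamma x^\gamma+(1-q^\gamma)y^\gamma.$$
This is at least $(qx+(1-q)y)^\gamma$, since concavity gives $(qx+(1-q)y)^\gamma-(qx)^\gamma\le y^\gamma-(qy)^\gamma$. ∎

Next we allow parallel elements, for the weights needed in Section 4. Put
$$\lambda=\tfrac{13}{12}.$$
Call a pair $(c,\sigma)$ *standard* if it is $(k,\frac12)$ or $(\frac1k,2^{-k})$ for an integer $k\ge2$. For a nonempty finite family $X$ of standard pairs $(c_e,\sigma_e)$, define
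$$c_X=\sum_{e\in X}c_e,\qquad \pi_X=\frac{c_X}{1+c_X},$$
$$A_X=2\prod_{e\in X}(1-\sigma_e)-\prod_{e\in X}(1-2\sigma_e),\qquad \sigma_X=1-\frac{\prod_{e\in X}(1-\sigma_e)}{A_X}.$$
Then $A_X>0$, with $A_X=1$ for a singleton, and $0\le\sigma_X\le\frac12$. Direct calculation gives
$$\frac{1-2\sigma_X}{1-\sigma_X}=\prod_{e\in X}\frac{1-2\sigma_e}{1-\sigma_e},\qquad A_{X\cup\{g\}}=A_X(1-2\sigma_X\sigma_g)\quad(g\notin X).\tag{3}$$

**Lemma 6.** *Every such family satisfies:*

1. $\sigma_X\le\frac34\pi_X$;
2. $1-2^{1/3}\sigma_X\ge(1+\lambda c_X)^{-7/8}$;
3. $2^{1/3}\sigma_X\le c_X/(\lambda+c_X)$.

*Proof.* Part 1 is clear for singletons and when $c_X\ge2$. Otherwise it is equivalent to $\frac{1-2\sigma_X}{1-\sigma_X}\ge\psi(c_X)$, where $\psi(c)=\frac{4-2c}{4+c}$. On $[0,2)$ the function $\log\psi$ is concave and vanishes at $0$, so it is subadditive. Part 1 now follows from (3).

For part 2, put $c=\min\{c_X,2\}$. Since $2^{1/3}<1.26$, we have $2^{1/3}\sigma_X\le0.945\,c/(1+c)$. It therefore suffices to show that
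$$\tfrac78\log(1+\lambda c)+\log(1+0.055c)-\log(1+c)\ge0.$$
The left side vanishes at $c=0$. Its derivative is
$$\frac{7(143c^2-65c+8)}{19200(1+\lambda c)(1+0.055c)(1+c)},$$
which is positive because $65^2<4\cdot143\cdot8$.

If $c_X\ge\frac12$, part 3 follows from part 1 and $0.945(\lambda+c_X)\le1+c_X$. If $c_X<\frac12$, every member is $(1/k_e,2^{-k_e})$ with $k_e\ge3$. Then (3) gives
$$\sigma_X\le\frac{\sigma_X}{1-\sigma_X}\le\sum_{e\in X}\frac1{2^{k_e}-1}\le\frac37c_X.$$
Since $1.26\cdot\frac37<1/(\lambda+\frac12)$, part 3 follows. ∎

**Proposition 7.** *Let $N$ be a loopless matroid whose elements carry standard pairs $(c_e,\sigma_e)$. Let $Y(t)$ contain each $e$ independently with probability $tc_e/(1+tc_e)$. Let $\bar I(t)$ be the probability that $Y(t)$ is independent, conditioned on its meeting each parallel class at most once. Put $\bar A=A(N;\sigma)/\prod_XA_X$, where $X$ runs over the parallel classes. Then*
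$$\bar A\ge\bar I(\lambda)^{7/8}\qquad\text{and}\qquad\bar A\ge\bar I(1/\lambda).$$

*Proof.* Let $\bar N$ be the simplification of $N$. In the sum defining $A(N;\sigma)$, the empty subset of a class $X$ has weight $\prod(1-\sigma_e)=A_X(1-\sigma_X)$. The nonempty subsets have total signed weight $\prod(1-\sigma_e)-\prod(1-2\sigma_e)=A_X\sigma_X$. Hence $\bar A=A(\bar N;(\sigma_X))$.

Similarly, $\bar I(t)=I(\bar N;p)$ with $p_X=tc_X/(1+tc_X)$. Apply Lemma 4 to $\bar N$. Then apply Lemma 5 with $\gamma=\frac78$ and with $\gamma=1$, using parts 2 and 3 of Lemma 6. ∎

## 3. An upper bound for spanning trees

For positive weights $c$, let $\tau(N;c)=\sum_B\prod_{e\in B}c_e$, summed over the bases. Define $b(c)\ge1$ by
$$\log b(c)=1+s-\sqrt{1+s^2}+\log\frac{1+\sqrt{1+s^2}}2,\qquad s=\frac{2c}{\mathrm e}.$$

The next lemma is an edge-by-edge analogue of McKay's bound for regular graphs [14]. It uses the weighted Ihara–Bass identity [1, 21], whose short derivation we include.

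**Lemma 8.** *If $N$ is graphic, then $\tau(N;c)\le\prod_eb(c_e)$.*

*Proof.* We may assume that $N=M(G)$, where $G$ is connected and loopless with $n$ vertices. Put $\varepsilon=\mathrm e/n$. Replace each edge by two opposite arcs $a,\bar a$, each with the weight of the edge. Say that $a'$ *follows* $a$ if $a'\ne\bar a$ and the tail of $a'$ is the head of $a$.

By Brouwer's theorem there are numbers $t_a\in(0,1)$ with
$$t_a=\frac{c_a}{c_a+\varepsilon+\sum_{a'\text{ follows }a}c_{a'}(1-t_{a'})}.$$
Put
$$z_a=c_a(1-t_a),\qquad\delta_a=1-t_at_{\bar a},\qquad d_v=\varepsilon+\sum_{\mathrm{tail}(a)=v}z_a.$$
The fixed-point equation gives
$$z_a=t_a\Big(\varepsilon+\sum_{a'\text{ follows }a}z_{a'}\Big),\qquad d_{\mathrm{head}(a)}=\frac{z_a}{t_a}+z_{\bar a}=\frac{c_a\delta_a}{t_a}.\tag{4}$$

Let $B_{aa'}=t_a$ if $a'$ follows $a$, and let $B_{aa'}=0$ otherwise. By (4), $Bz<z$ coordinatewise, so the nonnegative matrix $B$ has spectral radius less than $1$. Hence
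$$\det(\mathrm{Id}-B)=\exp\Big(-\sum_{k\ge1}\operatorname{tr}(B^k)/k\Big)\le1.$$

Write $B=D(SR-J)$. Here $D=\operatorname{diag}(t_a)$, the permutation matrix $J$ reverses arcs, $S_{av}=\mathbf 1[\mathrm{head}(a)=v]$, and $R_{va}=\mathbf 1[\mathrm{tail}(a)=v]$. Then
$$\det(\mathrm{Id}-B)=\det(\mathrm{Id}+DJ)\,\det\big(\mathrm{Id}-R(\mathrm{Id}+DJ)^{-1}DS\big).$$
The first factor is $\prod_e\delta_e$, where $\delta_e$ is the common value of $\delta_a$ on the two arcs of $e$. Also $(\mathrm{Id}+DJ)^{-1}=\operatorname{diag}(\delta_a^{-1})(\mathrm{Id}-DJ)$.

For an arc $a$ from $u$ to $v$, (4) shows that row $a$ of $(\mathrm{Id}+DJ)^{-1}DS$ has entry $c_a/d_v$ at $v$ and entry $-c_at_a/d_u$ at $u$. The matrix in the second factor is therefore $(\mathcal L+\varepsilon\,\mathrm{Id})\operatorname{diag}(d_v^{-1})$, where $\mathcal L$ is the weighted Laplacian.

The matrix-tree theorem gives $\det(\mathcal L+\varepsilon\,\mathrm{Id})\ge\varepsilon n\,\tau(N;c)$. Thus
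$$1+\log\tau(N;c)\le\sum_v\log d_v-\sum_e\log\delta_e.\tag{5}$$

Split each term $\log d_v$ according to $1=\varepsilon/d_v+\sum_{\mathrm{tail}(a)=v}z_a/d_v$. The terms $\varepsilon(\log d_v)/d_v$ sum to at most $n\varepsilon/\mathrm e=1$.

For an edge of weight $c$, with arc $a$ from $u$ to $v$, put $x=z_a/d_u$ and $y=z_{\bar a}/d_v$. Then $x,y>0$, and (4) gives
$$1-x=\frac{1-t_{\bar a}}{\delta_a},\qquad1-y=\frac{1-t_a}{\delta_a},\qquad1-x-y=\frac{(1-t_a)(1-t_{\bar a})}{\delta_a}>0.$$
The contribution $x\log d_u+y\log d_v-\log\delta_a$ of this edge to (5) is therefore
$$h(x,y)=x\log\frac{c(1-x-y)}{x(1-x)}+y\log\frac{c(1-x-y)}{y(1-y)}+\log\frac{(1-x)(1-y)}{1-x-y}.$$

It remains to show that $h\le\log b(c)$. We have
$$h_x=\log\frac{c(1-x-y)}{x(1-x)}-1,\qquad h_{xx}<0,\qquad h_{xx}h_{yy}-h_{xy}^2=\frac{(1-x)(1-y)+xy}{xy(1-x)(1-y)}>0.$$
So $h$ is concave. It has a critical point at $x=y=(1+s-\sqrt{1+s^2})/2$. Its value there is $2x+\log\frac{(1-x)^2}{1-2x}=\log b(c)$. ∎

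Put $\kappa(c)=\min\{1+c,\ b(c)\}$ in the graphic case, and $\kappa(c)=\min\{1+c,\ c\,b(1/c)\}$ in the cographic case.

**Corollary 9.** *In either case, $\tau(N;c)\le\prod_e\kappa(c_e)$. For any one element $e$, the factor $\kappa(c_e)$ may be replaced by $\max\{1+\frac12c_e,\ \frac12+c_e\}$.*

*Proof.* First apply deletion–contraction to the elements with $\kappa(c_e)=1+c_e$. Then use Lemma 8 and the identity $\tau(N^*;c)=\tau(N;1/c)\prod_ec_e$.

For the second assertion, write $\tau(N;c)=(x+c_ey)\prod_{f\ne e}\kappa(c_f)$, where the two terms correspond to bases avoiding and containing $e$. The first assertion gives $x,y\le1$.

It also gives $2xy\le1$. This is trivial if $e$ is a loop or coloop. Otherwise apply the first assertion to the 2-sum of two copies of $N$ along $e$. Hence $x+y\le1+xy\le\frac32$, and the claim follows. ∎

Finally, put
$$\mu=\lambda^{-7/8}=0.9323589\ldots,\qquad W(c)=(1+\lambda c)^\varphi\,\kappa(\mu c)^\theta.$$
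By the weighted arithmetic–geometric mean inequality,
$$W(c)\le1+(\varphi\lambda+\theta\mu)c\le1.003(1+c).\tag{6}$$
We need the following values, rounded to five decimals.

| $c$ | $\log\kappa(\mu c)$, graphic | $\log W(c)$, graphic | $\log\kappa(\mu c)$, cographic | $\log W(c)$, cographic |
|---|---|---|---|---|
| $1/2$ | 0.31400 | 0.36947 | 0.30729 | 0.36589 |
| $1$ | 0.57437 | 0.64885 | 0.57357 | 0.64842 |
| $2$ | 0.97351 | 1.05712 | 0.97948 | 1.06031 |

## 4. Matroids in which every element is in a series or parallel pair

Call an element *plain* if it belongs to no 2-element circuit and no 2-element cocircuit.

**Proposition 10.** *Theorem 2 holds if $M$ has no plain element.*

The proof occupies this section. Since $\Psi$ is multiplicative over components, assume that $M$ is connected.

In a connected matroid with at least three elements, nontrivial parallel classes are disjoint from nontrivial series classes. Indeed, a 2-element circuit and a 2-element cocircuit that meet must coincide, and they then form a component.

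So, unless $M=U_{1,2}$, the nontrivial classes partition $E(M)$. Keep one element from each class. Delete the other elements of each parallel class and contract the other elements of each series class. The result is a connected matroid $N$, the *core*. An element $e$ of $N$ has *type* $P_k$ or $S_k$ if it represents a parallel or series class of size $k=k_e\ge2$.

### 4.1. Small cores

Suppose that $M=U_{1,2}$ or $|E(N)|\le2$. Then $M$ is the matroid of a cycle of length $l+1$ with one edge replaced by $k$ parallel edges, for some $k,l\ge1$. We have
$$\tau=kl+1,\qquad\alpha=2(2^l-1),\qquad\alpha^*=2(2^k-1),\qquad\mathrm{se}\le l.$$
If $k=l=1$, then $\Psi=1/(KL)<0.995$.

Otherwise put $q_j=\sqrt{(j^2+1)/2}\,/(2^j-1)^\varphi$. Then $q_1=1$, $q_2<0.95$ and $q_3<0.91$. For $j\ge3$ we have $q_{j+1}/q_j\le\sqrt{1.7}/2^\varphi<0.95$. So $q_j\le0.98^j$ for $j\ge2$. With $j=\max\{k,l\}$, the Cauchy–Schwarz inequality gives
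$$\Psi\le q_kq_lL^{-l}\le(0.98/0.998)^j<0.995.$$

From now on $|E(N)|\ge3$.

### 4.2. A product bound

Assign the following parameters to the elements of $N$.

| type | $c_e$ | $\sigma_e$ | $\rho_e$ | $n_e$ |
|---|---|---|---|---|
| $P_k$ | $k$ | $1/2$ | $2^{-k}$ | $(k+1)\,2^{-\theta-k\varphi}K^{1-k}$ |
| $S_k$ | $1/k$ | $2^{-k}$ | $1/2$ | $(k+1)\,2^{-k\theta-\varphi}L^{1-k}$ |

Both $(c_e,\sigma_e)$ and $(1/c_e,\rho_e)$ are standard pairs.

Counting lifts of bases gives $\tau(M)=\tau(N;c)\prod_e\frac{k_e+1}{1+c_e}$.

In $\alpha(M)=\sum_X(-1)^{\nu(X)}$, a parallel class contributes signed weights $1$ and $1$ to the absence and presence of its representative. A series class contributes $2^k-1$ and $1$. Hence $\alpha(M)=A(N;\sigma)/\prod_e\sigma_e$, and dually $\alpha^*(M)=A(N^*;\rho)/\prod_e\rho_e$.

Let $Y(t)$ contain each $e$ independently with probability $tc_e/(1+tc_e)$. The three identities combine to give
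$$\Psi(M)=\frac{\mathbb P(Y(1)\text{ is a basis of }N)}{A(N;\sigma)^\theta A(N^*;\rho)^\varphi}\prod_en_e.\tag{7}$$

The core may itself have series and parallel pairs. Partition $E(N)$ into *cells*: its nontrivial parallel classes, its nontrivial series classes, and the remaining singletons. For each cell $X$ we define four quantities.

* If $X$ is a parallel cell or a singleton, put $C_X=\sum_{e\in X}c_e$. Let $J_X(t)$ be the probability that $Y(t)$ contains at most one element of $X$. Compute $A_X$ from the pairs $(c_e,\sigma_e)$, and put $n_X=J_X(1)A_X^{-\theta}\prod_{e\in X}n_e$.
* If $X$ is a series cell, put $C_X=(\sum_{e\in X}1/c_e)^{-1}$. Let $J_X(t)$ be the probability that $Y(t)$ omits at most one element of $X$. Compute $A_X$ from the pairs $(1/c_e,\rho_e)$, and put $n_X=J_X(1)A_X^{-\varphi}\prod_{e\in X}n_e$.

Let $N'$ be the minor of $N$ obtained by reducing each cell to one element. Condition on the events defining the $J_X(t)$. Each parallel cell is then occupied, and each series cell is full, with odds $tC_X$. Therefore
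$$\mathbb P(Y(t)\text{ is a basis of }N)=\tau(N';tC)\prod_X\frac{J_X(t)}{1+tC_X}.\tag{8}$$

Put
$$\bar A=\frac{A(N;\sigma)}{\prod_{X\text{ parallel}}A_X},\qquad\bar A^*=\frac{A(N^*;\rho)}{\prod_{X\text{ series}}A_X}.$$
Apply the first inequality of Proposition 7 to $N$. Apply the second to $N^*$ and the complement of $Y(\lambda)$. This gives
$$\mathbb P(Y(\lambda)\text{ is independent})\le\bar A^{8/7}\prod_{X\text{ parallel}}J_X(\lambda),$$
$$\mathbb P(Y(\lambda)\text{ is spanning})\le\bar A^*\prod_{X\text{ series}}J_X(\lambda).$$
By Harris's inequality, the probability of being a basis is at most the product of these two probabilities. So (8) yields
$$\tau(N';\lambda C)\le\bar A^{8/7}\bar A^*\prod_X(1+\lambda C_X).$$

Since $\lambda^\varphi\mu^\theta=1$, homogeneity and Corollary 9 now give
$$\tau(N';C)=\tau(N';\lambda C)^\varphi\,\tau(N';\mu C)^\theta\le\bar A^\theta(\bar A^*)^\varphi\prod_XW(C_X).$$
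Together with (7), and (8) at $t=1$, this proves
$$\Psi(M)\le\prod_X\frac{n_XW(C_X)}{1+C_X}.\tag{9}$$

### 4.3. Estimating the factors

Call the following four kinds of cell *special*. The last two columns give the logarithm of the third, rounded to five decimals.

| cell | $C_X$ | $(1+C_X)/n_X$ | graphic | cographic |
|---|---|---|---|---|
| one $S_2$ | $1/2$ | $2^\theta L$ | 0.36968 | 0.36768 |
| two $S_2$ in parallel | $1$ | $(7/2)^\theta L^2$ | 0.66814 | 0.66414 |
| two $P_2$ in series | $1$ | $(7/2)^\varphi K^2$ | 0.66691 | 0.67266 |
| one $P_2$ | $2$ | $2^{1+\varphi}K$ | 1.05776 | 1.06063 |

Each entry exceeds the corresponding value of $\log W(C_X)$ in Section 3. So every special cell contributes a factor less than $1$ to (9).

If there is a special cell, use the second assertion of Corollary 9 on one such cell. For $C_X=\frac12,1,2$, this replaces $\log\kappa(\mu C_X)$ by a number less than $0.21$, $0.39$, $0.87$, respectively. The factor of that cell then falls below $\exp(-0.09\theta)<0.995$.

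By (6), it now suffices to prove the following claim, since $1.003\cdot0.99<0.995$.

**Claim.** *Every non-special cell has $n_X\le0.99$.*

From the definition, $n_e\le1.042$ if $k_e=2$, and $n_e\le0.965$ if $k_e=3$. For $k\ge3$, increasing $k$ by one multiplies $n_e$ by at most $0.87$. So $n_e\le0.84$ if $k_e\ge4$.

For a nonempty subset $Z$ of a cell $X$, define $n_Z$ by the same formula as $n_X$. Compute $\pi_Z$ and $\sigma_Z$ from the standard pairs used for that cell, and write $\pi_g=\pi_{\{g\}}$. Note that $\pi_Z\ge\pi_e\ge1/(k_e+1)$ for $e\in Z$.

Adding an element $g$ to $Z$ multiplies $J_Z(1)$ by $1-\pi_Z\pi_g$. By (3) and Lemma 6, it multiplies $A_Z$ by at least $\max\{\frac12,1-\frac98\pi_Z\pi_g\}$. Since $\varphi<\theta$, both kinds of cell satisfy
$$n_{Z\cup\{g\}}\le n_Z\,n_g\,f(\pi_Z\pi_g),\qquad f(z)=\frac{1-z}{\max\{\frac12,\ 1-\frac98z\}^\theta}.$$
The function $f$ is decreasing on $[0,1]$, with
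$$f(0)=1,\qquad f(\tfrac1{12})<0.967,\qquad f(\tfrac19)<0.955,\qquad f(\tfrac29)<0.907.$$

Call $e$ *small* if $k_e=2$. If $X$ has no small element, then $n_X\le0.965$.

If $Z$ contains a small element, adding an element cannot increase $n_Z$, because $1.042f(\frac19)<1$. A non-special cell with a small element contains a subset $Z$ of one of three kinds, so it is enough to bound $n_Z$ for these.

1. *A small element and a non-small element.* Then $n_Z\le1.042\max\{0.965f(\frac1{12}),\,0.84\}<0.98$.
2. *Two small elements, at least one with $\pi_e=\frac23$.* Then $n_Z\le1.042^2f(\frac29)<0.985$.
3. *Three small elements, each with $\pi_e=\frac13$.* In a parallel cell, $n_Z=20/(L^3\,46^\theta\,8^\varphi)<0.9895$. In a series cell, $n_Z=20/(K^3\,8^\theta\,46^\varphi)<0.98$.

This proves the claim and Proposition 10. ∎

## 5. Proof of Theorem 2

Contracting a plain element creates parallel pairs when the element lies in triangles. The next two lemmas compensate for this. A *long line* is a rank-two flat containing three parallel classes, which is the maximum possible in a binary matroid.

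**Lemma 11.** *Let $M$ be graphic or cographic, and let $0\le a\le3$. If a non-loop $e$ lies on at least $a$ long lines, then $\alpha(M)\ge(a+2)\,\alpha(M/e)$.*

*Proof.* Induct on $|E(M)|$. If $M/e$ has a loop, the right side is zero. Otherwise, deleting parallel copies changes neither side, so assume that $M$ is simple. Fix distinct triangles $T_1,\dots,T_a$ through $e$.

Suppose that some $h\ne e$ lies in none of the flats $\mathrm{cl}(T_i\cup T_j)$, where $i=j$ is allowed. The triangles then span distinct long lines in both $M\setminus h$ and $M/h$. The identity $\alpha(Q)=\alpha(Q\setminus h)+\alpha(Q/h)$ holds for every non-loop $h$ of a matroid $Q$. Apply it to $M$ and $M/e$, and use induction.

Suppose now that there is no such $h$. Since $M$ is binary with no Fano restriction, it has rank $a+1$, and each plane $\mathrm{cl}(T_i\cup T_j)$ has at most one point outside the triangles. In a binary representation write $T_i=\{e,f_i,f_i+e\}$. Each extra point is $f_i+f_j$ or $f_i+f_j+e$.

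If there are at most two extra points, replace some $f_i$ by $f_i+e$ so that all of them have the form $f_i+f_j$. If there are three, then $M$ is simple of rank four with ten elements. A simple cographic matroid of rank four has at most nine elements, so $M=M(K_5)$.

In every case, $M$ is the matroid of the join of the edge $e$ with a simple graph on $a$ vertices. The possible pairs $(\alpha(M),\alpha(M/e))$ are:

* $(2,1)$ for $a=0$;
* $(6,2)$ for $a=1$;
* $(18,4)$ and $(24,6)$ for $a=2$;
* $(54,8)$, $(72,12)$, $(96,18)$ and $(120,24)$ for $a=3$.

Each satisfies the inequality. ∎

The second lemma is an instance of Rayleigh monotonicity [8].

**Lemma 12.** *If a non-loop $e$ of a regular matroid $M$ lies on $a\ge1$ long lines, then $\tau(M/e)\le\frac2a\,\tau(M\setminus e)$.*

*Proof.* Take a totally unimodular representation of full row rank, with columns $v_h$. Put $Q=\sum_{h\ne e}v_hv_h^{\mathsf T}$ and $\xi=Q^{-1}v_e$. By the Cauchy–Binet formula, $R:=\xi\cdot v_e$ equals $\tau(M/e)/\tau(M\setminus e)$.

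Each long line supplies a pair $f,g$ with $v_e=\pm v_f\pm v_g$. For such a pair, $R^2\le2(\xi\cdot v_f)^2+2(\xi\cdot v_g)^2$. The pairs are disjoint, so summing gives $aR^2\le2\xi^{\mathsf T}Q\xi=2R$. ∎

*Proof of Theorem 2.* Fix the graphic or the cographic case. Induct on the number of plain elements, with Proposition 10 as the base.

Let $e$ be plain and lie on exactly $a$ long lines. Put $M_0=M\setminus e$ and $M_1=M/e$. Let $M_2$ be obtained by replacing $e$ with two elements in series. All three matroids are in the same class as $M$, are nonempty, have no loops or coloops, and have fewer plain elements. Moreover,
$$\mathrm{pe}(M_0)=\mathrm{pe}(M_2)=\mathrm{pe}(M),\qquad\mathrm{pe}(M_1)=\mathrm{pe}(M)+a,$$
$$\mathrm{se}(M_0)\ge\mathrm{se}(M_1)=\mathrm{se}(M),\qquad\mathrm{se}(M_2)=\mathrm{se}(M)+1.$$

Write $\tau_i,\alpha_i,\alpha_i^*$ for the invariants of $M_i$. Each of $\tau,\alpha,\alpha^*$ takes on $M$ the sum of its values on $M_0$ and $M_1$. Also
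$$\tau_2=2\tau_0+\tau_1,\qquad\alpha_2=3\alpha_0+\alpha_1,\qquad\alpha_2^*=\alpha_0^*+\alpha_1^*.$$

Put $u=\alpha_1/\alpha_0$ and $w=\alpha_0^*/\alpha_1^*$. Lemma 11, applied to $M$ and to $M^*$, gives
$$0<u\le\frac1{1+\min\{a,3\}},\qquad0<w\le1.$$
Let $x$ and $y$ be $\tau_0$ and $\tau_1$ divided by $0.995\,K^{\mathrm{pe}(M)}L^{\mathrm{se}(M)}\alpha_0^\theta(\alpha_1^*)^\varphi$. Since $L\le1$, induction gives
$$x\le w^\varphi,\qquad y\le K^au^\theta,\qquad2x+y\le L(3+u)^\theta(1+w)^\varphi.\tag{10}$$
We must prove that
$$x+y\le(1+u)^\theta(1+w)^\varphi.\tag{11}$$

**Case $a=0$.** Hölder's inequality gives $w^\varphi+u^\theta\le(1+u)^\theta(1+w)^\varphi$.

**Case $a=1$.** Write $4(x+y)=(2x+y)+2x+3y$. By (10) and Hölder's inequality,
$$4(x+y)\le\Big[L(3+u)^\theta+\big(2^{1/\theta}+(3K)^{1/\theta}u\big)^\theta\Big](1+w)^\varphi.$$
Put $v=u/(1+u)\le\frac13$. The bracket equals $(1+u)^\theta g(v)$, where
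$$g(v)=L(3-2v)^\theta+\big(2^{1/\theta}(1-v)+(3K)^{1/\theta}v\big)^\theta.$$
Here $2^{1/\theta}\approx3.6680$, while $(3K)^{1/\theta}\approx8.4743$ in the graphic case and $8.5201$ in the cographic case. On $[0,\frac13]$ we have
$$g'(v)/\theta\ge-2+4.8/\sqrt{5.3}>0.$$
Finally, $g(\frac13)\approx3.9977$ in the graphic case and $3.9983$ in the cographic case. So $g(v)<4$, which proves (11).

**Case $2\le a\le5$ and $u\le u_a$,** where $u_2=\frac13$, $u_3=\frac14$ and $u_4=u_5=\frac16$. The condition on $u$ is automatic for $a=2,3$. Consider
$$F(u,w)=\frac{w^\varphi+K^au^\theta}{(1+u)^\theta(1+w)^\varphi}.$$
Its derivative in $u$ has the sign of $K^au^{-\varphi}-w^\varphi$, which is positive. Its derivative in $w$ has the sign of $w^{-\theta}-K^au^\theta$, which is positive at $u=u_a$ by the table below. Thus $F(u,w)\le F(u_a,1)$. The table also shows that $F(u_a,1)<1$, which proves (11).

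| $a$ | $1+1.045^a\,u_a^\theta$ | $2^\varphi(1+u_a)^\theta$ |
|---|---|---|
| $2$ | $<1.608$ | $>1.611$ |
| $3$ | $<1.545$ | $>1.556$ |
| $4,5$ | $<1.480$ | $>1.5003$ |

**The remaining cases.** Either $a\in\{4,5\}$ and $u>\frac16$, or $a\ge6$. In the first case, the table gives $1+\frac2a\le\frac32<2^\varphi(1+u)^\theta$. In the second, $1+\frac2a\le\frac43<2^\varphi$. In both cases Lemma 12 yields
$$x+y\le\Big(1+\frac2a\Big)w^\varphi\le(1+u)^\theta(2w)^\varphi\le(1+u)^\theta(1+w)^\varphi.$$

This proves (11) and completes the induction. ∎

## 6. Proof of Theorem 3

Let $D_n$ be the direct sum of $n$ circuits of size $g$. It has $(2^g-1)^n$ independent sets. The size of a uniformly random independent set is a sum of $n$ independent, identically distributed variables, with mean strictly between $1$ and $g/2$.

For large $n$, at least half of the independent sets therefore have size in $[n,gn/2]$. Choose $r$ in this interval so that at least $(2^g-1)^n/(gn)$ of them have size $r$. Let $M_n$ be the truncation of $D_n$ to rank $r$.

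For large $n$, the $n$ original circuits remain circuits and $M_n$ has girth $g$. A set of rank less than $r$ has at most $\frac g{g-1}r\le\frac34gn$ elements. So every cocircuit has at least $gn/4\ge g$ elements.

By the broken-circuit theorem, $\alpha(M_n)$ counts the sets that contain no broken circuit. Each original circuit excludes two of its $2^g$ subsets, so $\alpha(M_n)\le(2^g-2)^n$. Also $\alpha^*(M_n)\le2^{gn}$. Hence
$$\frac{\tau(M_n)^2}{\alpha(M_n)\alpha^*(M_n)}\ge\frac1{(gn)^2}\left(\frac{(2^g-1)^2}{(2^g-1)^2-1}\right)^n\longrightarrow\infty.$$

The matroid $M_n\oplus M_n^*$ has girth and cogirth $g$. Its ratio $\tau/\max\{\alpha,\alpha^*\}$ equals the left side above. ∎
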